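\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak}

\title[Robust transitivity and center exponents]{Robust transitivity forces non-zero center exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a diffeomorphism of a closed manifold is a $C^1$-limit of diffeomorphisms with a trapping region whenever all Lyapunov exponents vanish along one bundle, of any dimension, of a dominated splitting. Hence an affine diffeomorphism of a compact homogeneous space, such as a toral automorphism, is $C^1$-robustly transitive only if it is Anosov. Also, every $C^1$-robustly transitive partially hyperbolic diffeomorphism with one-dimensional center has a hyperbolic periodic point.
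\end{abstract}

\maketitle

\section{Introduction}

Kan's partially hyperbolic diffeomorphism \cite{Kan94} of $\mathbb T^2\times[0,1]$,
\[
(x,y,t)\mapsto\Big(3x+y,\ 2x+y,\ t+\frac{t(1-t)}{32}\cos(2\pi x)\Big),
\]
was shown to be topologically transitive by Xia \cite{Xia23}. The argument starts from two fixed points whose center multipliers, $31/32$ and $33/32$, lie on either side of $1$. A diffeomorphism is \emph{$C^k$-robustly transitive} if all its $C^k$-small perturbations are transitive. For boundary-preserving maps with interval center leaves and $k\ge2$, Li, Shi and Xia \cite{LSX25} characterized this property by a configuration of the same kind. On closed manifolds, the classical examples of Shub (see \cite{HPS77}), Ma\~n\'e \cite{Ma78} and Bonatti--D\'iaz \cite{BD96} also rely on contraction or expansion in the center. We ask whether center hyperbolicity is necessary.

For the measure-theoretic counterpart, stable ergodicity, it is not. Time-one maps of geodesic flows of hyperbolic surfaces \cite{GPS94} and ergodic toral automorphisms with two-dimensional center \cite{RH05,AU26} are stably ergodic in suitable smooth topologies, although they act isometrically on the center.

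The topological side is less well understood. The question whether a non-Anosov affine diffeomorphism can be robustly transitive goes back to \cite{HPS77,GPS94}; see \cite{RRU07} and the introduction of \cite{TZ26}. Two related questions, also discussed in \cite{TZ26}, are whether a robustly transitive diffeomorphism can have an isometric center, and whether it can have no periodic point \cite{BG10}.

Bonatti, D\'iaz and Pujals \cite{BDP03} proved that a $C^1$-robustly transitive diffeomorphism has a dominated splitting whose extremal bundles contract and expand volume. This puts no condition on the exponents of the middle bundles. Following a strategy of Bonatti and Guelman \cite{BG10}, Shi \cite{Shi14} showed that the partially hyperbolic automorphisms of three-dimensional Heisenberg nilmanifolds are not $C^1$-robustly transitive. In the other direction, Tsujii and Zhang \cite{TZ26} showed that time-one maps of generic volume-preserving Anosov flows in dimension three are $C^k$-robustly transitive for large $k$. Crovisier and Potrie \cite{CP26} proved that, for one-dimensional center, a $C^1$-open and dense set of maps are either robustly transitive or have a trapping region. Their dichotomy does not decide the case of a given map.

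We show that in the $C^1$ topology center hyperbolicity is always necessary. A \emph{trapping region} for $g$ is an open set $U\ne\varnothing,M$ with $g(\overline U)\subset U$. It persists under $C^0$-small perturbations and, on a connected manifold, excludes transitivity. An invariant splitting is \emph{dominated} if some iterate of the derivative stretches each unit vector of each bundle at most half as much as each unit vector of the next bundle at the same point.

\begin{maintheorem}\label{main}
Let $f_0$ be a $C^1$ diffeomorphism of a closed connected manifold $M$ with a dominated splitting $TM=E^s\oplus E^c\oplus E^u$, where $E^c\neq0$. Assume that, for every ergodic invariant probability measure, all Lyapunov exponents along $E^c$ are zero. Then every $C^1$-neighborhood of $f_0$ contains a $C^\infty$ diffeomorphism with a trapping region.

In particular, each bundle of a dominated splitting of a $C^1$-robustly transitive diffeomorphism carries a non-zero Lyapunov exponent for some ergodic measure.
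\end{maintheorem}

The dimension of $E^c$ is arbitrary, $E^c$ need not be integrable, and the iterates of $Df_0|_{E^c}$ need not be conformal or bounded. By \cite{TZ26}, the theorem fails in the $C^k$ topology for large $k$. In the $C^1$ topology it settles the first two questions above, and the third for one-dimensional center.

\begin{maincor}\label{cor-affine}
Let $G$ be a connected Lie group and $\Lambda$ a cocompact lattice. An affine diffeomorphism of $G/\Lambda$ is $C^1$-robustly transitive if and only if it is Anosov.
\end{maincor}

\begin{proof}[Proof of Corollary \ref{cor-affine}]
In a frame of right-invariant vector fields the derivative is a constant matrix. If this matrix has an eigenvalue of modulus one, its generalized eigenspaces give a splitting to which Theorem \ref{main} applies. Otherwise the map is Anosov and preserves volume. It is then transitive, and robustly so by structural stability.
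\end{proof}

For example, the automorphism of $\mathbb T^4$ given by the companion matrix of $t^4-t^3-t^2-t+1$ is stably ergodic by \cite{RH05}, but is not $C^1$-robustly transitive.

\begin{maincor}\label{cor-per}
Let $f$ be a $C^1$-robustly transitive diffeomorphism of a closed connected manifold with a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$, $E^c\ne0$. Then $Df$ preserves no continuous metric on $E^c$. If $\dim E^c=1$, then $f$ has a hyperbolic periodic point.
\end{maincor}

\begin{proof}[Proof of Corollary \ref{cor-per}]
By Theorem \ref{main}, some ergodic measure has a non-zero center exponent, which gives the first claim. If $\dim E^c=1$, this measure is hyperbolic and its splitting into stable and unstable spaces is dominated. Such a measure is a limit of hyperbolic periodic orbits \cite[Proposition 1.4]{Cr11}.
\end{proof}

The proof of Theorem \ref{main} works at a microscopic scale. We round the center coordinate to a grid and spread this operation over many iterates. Rounding is discontinuous, but it becomes a small Lipschitz perturbation on a set made of well-separated tiny clumps. In turn, rounding produces such clumps, and erases the memory of the set to which it was applied. This lets us construct the perturbation and the trapped set together.

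The idea of spreading a perturbation along an orbit comes from Pugh's closing lemma \cite{Pu67}. Topological towers were used for $C^1$ perturbations by Bonatti and Crovisier \cite{BC04}, and Avila and Bochi \cite{AB06} compressed most of the volume along Rokhlin towers. Here every orbit of the trapped set has to be controlled.

\section{Preliminaries}

In this section we prepare the map, build the towers, and define the perturbation attached to an arbitrary subset of $M$.

\subsection{Conventions and orbits of small period}

Fix $f_0$ as in Theorem \ref{main}. Let $s,c,u$ be the dimensions of the bundles ($s$ and $u$ may vanish) and $d=\dim M$. By the semi-uniform subadditive ergodic theorem \cite{Sc98},
\begin{equation}\label{subexp}
\lim_{|n|\to\infty}\frac1{|n|}\log\max_M\|Df_0^n|_{E^c}\|=0 .
\end{equation}
A \emph{constant} is a number depending only on $M$ and $f_0$, and $C$ denotes various constants. By \eqref{subexp} and domination, there are constants $\lambda>0$ and $K\ge\max(2,e^\lambda)$ such that every $f$ that is $C^1$-close to $f_0$ satisfies, for its own splitting,
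\begin{equation}\label{strong}
\|Df^{\pm1}\|\le K,\qquad \|Df^n|_{E^s}\|,\ \|Df^{-n}|_{E^u}\|\le Ce^{-\lambda n}\quad(n\ge0).
\end{equation}
The angles between the bundles are bounded below by a constant.

Fix a small $\delta\in(0,\lambda)$. Our perturbation will have size $C\delta$. We use a rate $\eta\in(0,\delta)$, a large integer $N$, the number $D=e^{2\eta N}$, and four numbers
\[
D^{-10}\ge\gamma\gg\kappa_0\gg\kappa_1\gg\tau .
\]
Each of the four is a negative power of $D$ with a \emph{constant} exponent, specified in Section \ref{sec-proof}. So we may choose $\eta$ so small that
\begin{equation}\label{eta}
\tau^{-100}\le e^{\delta N}\le e^{\lambda N}\le K^N .
\end{equation}
We then take $N$ large. In particular $D>CN/\eta$ for every constant $C$ that occurs. Finally, fix an integer $A$ with $D^A\ge K^{2N}$, and put
\[
Y=K^{2N}\tau^{-A},\qquad \Lambda_0=D^{10}.
\]
Note that $\gamma^A\le\tau^{100}$. Let $b:\mathbb R\to[0,1]$ be a fixed smooth non-decreasing function, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$.

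There is a constant $m_0$ such that $M$ has finite covers by arbitrarily small balls, colored by $0,\dots,m_0-1$, in which balls of one color are disjoint and the concentric balls of half the radius still cover. Put
\[
N_1=30(c+1)m_0N,\qquad N_2=(d+1)(4N_1+1).
\]

\begin{lem}\label{lem-prep}
There is a $C^\infty$ diffeomorphism $f$, at $C^1$-distance at most $C\eta$ from $f_0$, with the following properties.
\begin{enumerate}
\item $\|Df^n|_{E^c}\|\le D$ for $|n|\le N$.
\item The set $P$ of periodic points of period at most $N_2$ is finite and hyperbolic, and $f$ is linear near $P$ in the exponential charts at the points of $P$.
\item Each orbit in $P$ is of one of two types. It is \emph{attracting} if $\|Df^n|_{E^c}\|\le D^{1-n/(3N)}$ along it for all $n\ge0$. It is \emph{escaping} if it carries an invariant family of proper subspaces $F\subset E^c$ such that $Df^{-n}$ has norm at most $D^{1-n/(3N)}$ on $E^c/F$ for all $n\ge0$.
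\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{subexp} and the Kupka--Smale theorem, there is a smooth $f_1$, arbitrarily $C^1$-close to $f_0$, which satisfies (2), and (1) with $D^{1/10}$ in place of $D$. Near $P$ use coordinates $v=(x,y,z)\in E^u\oplus E^s\oplus E^c$. If an orbit of $P$ has only stable center eigenvalues, put $F=0$ and take the minus sign below. Otherwise let $F$ be the stable part of $E^c$ and take the plus sign. Let $\pi$ be the orthogonal projection of $E^c$ onto $F^\perp$. Set $f=f_1\circ h$, where
\[
h(v)=\big(x,\ y,\ z+(e^{\pm\eta\varphi(|v|)}-1)\pi z\big).
\]
Here $0\le\varphi\le1$, $\varphi=1$ near $0$, and both $\supp\varphi$ and $\sup|t\varphi'(t)|$ are as small as we wish.

Then $Dh$ is arbitrarily close to a block-diagonal matrix. By the cone criterion, the splitting of $f$ is arbitrarily close to that of $f_1$. An orbit segment of length at most $N_2$ that meets $\supp h$ stays in the linear charts. Along it, the center blocks preserve $F$, agree with $Df_1$ on $F$, and differ from $Df_1$ on $E^c/F$ by scalars in $[e^{-\eta},e^\eta]$. So a product of at most $N$ of them, or its inverse, has norm at most $CND^{1/5}e^{\eta N}<D/2$. This gives (1). On $P$ the scalar is $e^{\pm\eta}$, which gives (3).

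It remains to exclude new orbits of period at most $N_2$. Such an orbit meets $\supp h$, so it has $x=y=0$. Its class in $E^c/F$ is fixed by a linear map whose eigenvalues lie all inside, or all outside, the unit circle. Hence $z\in F$. On $F$ the map $f=f_1$ has only stable eigenvalues, so $z=0$.
\end{proof}

\subsection{Towers}

Four auxiliary objects are now chosen sufficiently small, in this order: a neighborhood $V$ of $P$, a colored cover by balls $O$, a scale $r>0$, and a number $\varepsilon>0$. We write $o(1)$ for errors that these choices make arbitrarily small. \emph{From now on, lengths in charts are measured in units of $r$.}

For a ball $O$ of color $i$ and $1\le j\le c+1$, the set
\[
B(O,j)=f^{t}(O),\qquad t=30N\big((c+1)i+j-1\big),
\]
is the $j$-th \emph{floor} of the \emph{tower} over $O$. If a floor meets $V$, we give it the linear chart of the nearby point of $P$. Otherwise we use the exponential chart at the image of the center of $O$. In both cases the coordinates are $(x,y,z)\in\mathbb R^u\times\mathbb R^s\times\mathbb R^c$, orthonormal in each of $E^u,E^s,E^c$ at the base point. The symbol $\Delta$ denotes the difference of a quantity at two points.

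Continuity of $Df$ and of the splitting gives the following \emph{linear approximation}. Take two points at a distance bounded independently of the four choices, and let $|n|\le CN$. Then $f^n$ acts on $\Delta x,\Delta y,\Delta z$, up to $o(1)$, by three separate linear maps satisfying \eqref{strong} and Lemma \ref{lem-prep}(1). This holds in the charts of floors, in the linear charts on $V$, and in exponential charts along the orbit. Between consecutive floors of a tower, the linear maps can be taken independent of the points.

We use the following form of Szab\'o's marker lemma.

\begin{thm}[\cite{HW17}, Lemma 4.1]\label{marker}
Let $f$ be a homeomorphism of a locally compact metrizable space of dimension at most $d$. Suppose that every orbit has more than $m'=(d+1)(4m+1)$ points. Then for each compact set $X$ there is an open set $U$ such that $U,f(U),\dots,f^m(U)$ are pairwise disjoint and $X\subset\bigcup_{|n|\le m'}f^n(U)$.
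\end{thm}

\begin{prop}\label{prop-tower}
There is $T_0\ge N_1$, a constant multiple of $N$, with the following property. For small $r$ there are smooth functions $\chi_B:M\to[0,2]$ with supports $\Sigma_B\subset B$, and neighborhoods $W^a$ and $W^e$ of the attracting and of the escaping orbits, such that:
\begin{enumerate}
\item[$(T_1)$] $\chi_{B(O,j+1)}=\chi_{B(O,j)}\circ f^{-30N}$, and the sets $f^n(\Sigma_B)$, for all floors $B$ and $0\le n<30N$, are pairwise disjoint.
\item[$(T_2)$] In the chart of $B$, $|\partial_z\chi_B|\le D^{-5T_0/N}$ and $|\partial_{(x,y)}\chi_B|\le K^{-5T_0}/Y$.
\item[$(T_3)$] If $q\notin W:=W^a\cup W^e$, or if $q\in\Sigma:=\bigcup\Sigma_B$, then the segment $f^n(q)$, $|n|\le T_0$, crosses all floors $B$ of some tower at points where $\chi_B=2$.
\item[$(T_4)$] In the linear charts, $W^e$ is bounded independently of the four choices, and $W^a\subset\{|x|,|y|\le K^{CN}Y,\ |z|\le D^C\}$.
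\end{enumerate}
\end{prop}

\begin{proof}
We combine three markers near $P$ with a global one. Let $G_4\ge2N_2+1$ be a constant multiple of $N$. Define downwards $S_{l-1}=20G_l$ for $l\le4$ and $G_l=3S_l$ for $l\le3$. Put $T_0=S_0+2N_1$.

Near an attracting orbit consider the three components $v=x,y,z$. Near an escaping orbit consider the two components $v$ in its stable and unstable spaces. On each component, $f$ or $f^{-1}$ acts by an exponentially contracting periodic linear cocycle $L$. For a radius $R$, put
\[
\alpha(v)=\sum_{n\ge0}b(|L^nv|/R),\qquad \bar\alpha=\max_{|v|\le R}\alpha(v),
\]
the maximum being taken over the whole periodic orbit. Then $\alpha(Lv)\le\alpha(v)$, and $\alpha(Lv)=\alpha(v)-1$ whenever $\alpha(v)>\bar\alpha$. In the attracting case $\|L^n\|\le D^{1-n/(3N)}$, so
\[
\bar\alpha\le4N,\qquad |d\alpha|\le D^2/R,\qquad \{\alpha\le\bar\alpha\}\subset\Big\{|v|\le R\max_{0\le n\le4N}\|L^{-n}\|\Big\}.
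\]
There we take $R=D^{C'}$ for $z$ and $R=K^{C'N}Y$ for $x$ and $y$, with $C'$ a large constant. In the escaping case we take $R$ so large that $d\alpha$ is as small as needed. Let $W$ be the set where $\alpha\le\bar\alpha$ for all components. This gives $(T_4)$.

Number the components by $l\le3$. Let $\varphi_l\in[0,1]$ be a smooth function of $\alpha_l$, equal to $1$ within distance $1/4$ of the numbers $\bar\alpha_l+j(S_l+\frac12)$, $j\ge1$, and supported within distance $3/10$ of them. Define $\tilde\varphi_l$ in the same way with $1/3$ and $2/5$. Multiply both by cut-off functions that are independent of $r$ and equal to $1$ on a neighborhood $V_1$ of $P$. We do this so that $\tilde\varphi_l=1$ near $\supp\varphi_l$, and $f^n(\supp\tilde\varphi_l)\subset V$ for $|n|\le T_0$. Visits of an orbit to $\supp\tilde\varphi_l$ are then at least $S_l$ apart. Moreover, any $G_l$ consecutive iterates in $V_1\cap\{\alpha_l>\bar\alpha_l\}$ include one where $\varphi_l=1$.

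Let $V_0$ be an open neighborhood of $P$ whose iterates of order $|n|\le S_0$ lie in $V_1$. Apply Theorem \ref{marker} in $M\setminus P$, with $m=N_1$, to $X=\bigcup_{|n|\le S_0}f^n(M\setminus V_0)$. We get a smooth $\varphi_4\in[0,1]$, compactly supported in $U$, such that any $G_4$ consecutive iterates in $X$ include one where $\varphi_4=1$. Put
\[
\chi=2\sum_{l=1}^4\varphi_l\prod_{l'<l}\ \prod_{|n|\le N_1}(1-\tilde\varphi_{l'}\circ f^n).
\]
The four terms have disjoint supports. The support of $\chi$ is disjoint from $W$ and from its own first $N_1$ iterates.

Let $q\notin W$. For some $l$, there is a forward or backward segment of length $S_{l-1}$ from $q$ in which any $G_l$ consecutive points include one where $\varphi_l=1$. The segment meets $\supp\tilde\varphi_{l'}$ at most once for each $l'<l$. Remove the times within $N_1$ of these visits or of the two ends. An interval of length at least $G_l$ remains. Hence $\chi(f^nq)=2$ for some $|n|\le S_0$.

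Finally, for $B=f^t(O)$ put $\chi_B=(\zeta_O\chi)\circ f^{-t}$, where $\zeta_O$ is a bump function supported in $O$ and equal to $1$ on the ball of half the radius. Properties $(T_1)$ and $(T_3)$ follow. Functions independent of $r$ have derivative $O(r)$ in our units. So $(T_2)$ follows from the bounds on $d\alpha$ if $C'$ is large.
\end{proof}

For $p\in\Sigma_B$, let $\cN(p)$ be the box $|\Delta x|_\infty\le4Y$, $|\Delta y|\le Y$, $|\Delta z|\le3D^2$ around $p$. By $(T_2)$, each $N\chi_{B'}$ varies by less than $1/100$ on a box of $D$ times this size.

\subsection{Analysis in the center direction}

The first $c$ floors of a tower are \emph{rounding} floors, and the last one is a \emph{squeezing} floor. Fix a floor $B$. For $0\le n\le N$, let $|z|_n=\|Df^nz\|$, computed at the base point of the chart. These Euclidean norms on $\mathbb R^c$, and the dual norms, are within a factor $D$ of $|\cdot|=|\cdot|_0$.

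Put $\kappa=\kappa_0$ on rounding floors and $\kappa=\kappa_1$ on squeezing floors. By \eqref{eta}, there is a non-decreasing sequence with $\nu_0=0$, $\nu_1=\tau^3$, $\nu_N=1-\kappa$, whose increments $\omega_n=\nu_{n+1}-\nu_n$ satisfy
\begin{equation}\label{schedule}
\omega_n\le\delta\min(\nu_n,1-\nu_n)\qquad(1\le n<N).
\end{equation}

For a covector $\xi\ne0$, let $v_n$ be the vector of least norm $|\cdot|_n$ with $\xi(v_n)=1$. Then $|\xi|_n|v_n|_n=1$. At time $n$ we shall push along $v_n$. The next lemma shows that the direction of the total push can still be prescribed. This is why no conformality is needed.

\begin{lem}\label{lem-covector}
For every unit vector $e$ there is $\xi$ with $\sum_{n<N}\omega_nv_n=(1-\kappa)e$. Any such $\xi$ satisfies $\xi(e)=1$, $1\le|\xi|\le D^2$ and $|v_n|\le D^2$.
\end{lem}

\begin{proof}
Minimize $\sum\omega_n\log|\xi|_n$ on the hyperplane $\xi(e)=1$. The differential of this function is $\xi'\mapsto\xi'(\sum\omega_nv_n)$. So at a minimum $\sum\omega_nv_n$ is a multiple of $e$, and applying $\xi$ gives the factor. The bounds follow from $\xi(e)=1$ and $|v_n|\le D^2/|\xi|$.
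\end{proof}

Identify the $z$-spaces of the floors of a tower by the linear approximation of $f^{30N}$. On the rounding floors choose successively pairs $(e_j,\xi_j)$ as in Lemma \ref{lem-covector}, with
\begin{equation}\label{triang}
\xi_j(e_l)=0\qquad(j<l\le c).
\end{equation}
If the first floor has the chart of an escaping point, we choose $\xi_1$ first. We take it to vanish on $F$, and scale it so that the resulting $e_1$ is a unit vector. We then translate the $z$-coordinate of this floor so that $\xi_1(z)=1/(2\Theta)$ at the periodic point. Here and below
\[
J_0=3^{(s+1)2^u},\quad Q=100(s+1)J_0,\quad \Theta=\sum_{i=0}^sQ^i,\quad \theta=(\theta_i)_{i=0}^s=(Q^i/\Theta)_{i=0}^s .
\]

\begin{defn}
Two points of a chart are \emph{$\rho$-linked} if $|\Delta z|\le\rho$ and $|\Delta y|\le\rho^AY$. Chains of such links define the \emph{$\rho$-components} of a set $G$. A \emph{$(\rho,\Lambda)$-clump} of $G$ is a union of $\rho$-components that has $z$-diameter at most $\rho/\Lambda$ and $y$-diameter at most $\tau^3Y$.
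\end{defn}

Let $\Gamma\subset M$ be any set, and $G=\Gamma\cap\Sigma_B$. For $\beta\in\mathbb Z^u$ put
\[
G_\beta=G\cap\{|x/Y-\beta|_\infty\le2\},\qquad \psi_\beta(x)=\prod_{i=1}^u\max(0,\,1-|x_i/Y-\beta_i|).
\]
The $\psi_\beta$ form a partition of unity, with at most $2^u$ non-zero terms at each point.

For $p\in G_\beta$, let $\rho_\beta(p)$ be the largest power of two $\rho\in[\tau,\gamma]$ such that the $\rho$-component of $p$ in $G_\beta$ is a $(\rho,\Lambda_0)$-clump. Let $\Omega_\beta(p)$ be this component. If there is no such $\rho$, put $\rho_\beta(p)=0$ and $\Omega_\beta(p)=\{p\}$. By maximality, the sets $\Omega_\beta(p)$ partition $G_\beta$, and $\rho_\beta$ is constant on each of them. Let $p_\beta^*$ be the lexicographically least point of the closure of $\Omega_\beta(p)$.

We attach to $p=(x,y,z)\in G$ a path $p_n=(x,y,z_n)$, $0\le n\le N$. On a \emph{squeezing floor},
\[
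a(p)=\sum_\beta\psi_\beta(x)\,z(p^*_\beta),\qquad z_n=z+\nu_n(a(p)-z).
\]
On a \emph{rounding floor} with covector $\xi$, put $y_0=0$ and
\[
w_i=\xi(z)+\Big(y_i-\sum_l\theta_ly_l\Big)\Big/Y\qquad(0\le i\le s).
\]
Thus $\theta\cdot w=\xi(z)$ and $w_i-w_0=y_i/Y$. The \emph{label} $\mathbf n_\beta(p)\in\mathbb Z^{s+1}$ has entries $\lfloor w_i(p^*_\beta)+\frac12\rfloor$. It satisfies $|\mathbf n_\beta(p)-w(p)|_\infty\le1$. Put
\begin{equation}\label{round}
a(p)=\sum_\beta\psi_\beta(x)\,\theta\cdot\mathbf n_\beta(p),\qquad z_n=z+(a(p)-\xi(z))\sum_{m<n}\omega_mv_m .
\end{equation}
Then $|a-\xi(z)|\le1$ and $\xi(z_n)=(1-\nu_n)\xi(z)+\nu_na$. On both kinds of floor, $|z_n-z|\le D^2$, and the steps $k_n=z_{n+1}-z_n$ satisfy $|k_n|_n\le\delta D$.

Define the \emph{move} $\cH_\Gamma:\Gamma\to M$ to be the identity outside $\Sigma$, and on $\Gamma\cap\Sigma_B$ let
\begin{equation}\label{move}
\cH_\Gamma(p)=\Big(x,\ y,\ z+\sum_{n<N}b\big(N\chi_B(p_n)-n\big)\,k_n(p)\Big).
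\end{equation}
It depends only on $\Gamma\cap\cN(p)$ and lies in $\Sigma_B$. It equals $p_N$ if $\chi_B(p)\ge1$, and it equals $p$ if $\chi_B(p)\le1/(5N)$. Since $N\chi_B$ is almost constant, there is an index $n<N$, \emph{the same for all $q\in G\cap\cN(p)$}, such that the coefficients in \eqref{move} are $1$ before $n$ and $0$ after $n$. So
\begin{equation}\label{stop}
\cH_\Gamma(q)=q_n+b\big(N\chi_B(q_n)-n\big)\,k_n(q).
\end{equation}

Call $p$ \emph{central} if $|z|\le D^{-3}$ and $|y|\le Y/D$. All labels of a central point vanish. Call $G$ \emph{good} if every $p\in G$ is central, or has $\rho_\beta(p)>0$ whenever $p\in G_\beta$.

To compare two paths, fix $x_*$ and take $p,q\in G$ with $|x-x_*|_\infty\le Y$. Call $\beta$ \emph{active} if $\psi_\beta(x_*)>0$; then $p,q\in G_\beta$. We \emph{freeze the weights}, that is, we replace $\psi_\beta(x)$ by $\psi_\beta(x_*)$. This changes $z_n$ and $k_n$ by at most
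\begin{equation}\label{freeze}
CD^2|x-x_*|/Y .
\end{equation}
The pair is \emph{regular} if one of the following holds:
\begin{enumerate}
\item[(a)] $\Omega_\beta(p)=\Omega_\beta(q)$ for all active $\beta$;
\item[(b)] $|\Delta y|\le\rho^AY$ and $|\Delta z|>\rho$ for some $\rho\in[\tau,\gamma]$;
\item[(c)] $G$ is good and $|\Delta y|\le\tau^AY$.
\end{enumerate}

\begin{lem}\label{lem-pair}
With frozen weights, a regular pair satisfies $|\Delta k_n|_n\le4\delta|\Delta z_n|_n$. Moreover:
\begin{enumerate}
\item On a rounding floor, $|\Delta z_n|\ge\kappa_0^2|\Delta z|$. In case (a), $|\Delta z_n|\le2D^4|\Delta z|$.
\item On a squeezing floor, $|\Delta z_n|$ is within a factor $2$ of $(1-\nu_n+\nu_n\Psi)|\Delta z|$. Here $\Psi$ is the total weight of the $\beta$ with $\Omega_\beta(p)\neq\Omega_\beta(q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\Omega_\beta(p)\ne\Omega_\beta(q)$, and put $\rho'=\max(\rho_\beta(p),\rho_\beta(q))$. If $\rho'>0$, the two points are not $\rho'$-linked. In both cases (b) and (c) it follows that $|\Delta z|\ge\rho'$. Hence
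\begin{equation}\label{centers}
|z(p_\beta^*)-z(p)|,\ |z(q^*_\beta)-z(q)|\le|\Delta z|/\Lambda_0 .
\end{equation}

On a squeezing floor this gives $|\Delta a-\Psi\Delta z|_m\le D^{-7}\Psi|\Delta z|_m$ for every $m$. So (2) holds in each norm $|\cdot|_m$, and
\[
|\Delta k_n|_n\le2\omega_n|\Delta z|_n\le2\delta(1-\nu_n)|\Delta z|_n\le4\delta|\Delta z_n|_n .
\]

On a rounding floor write $\Delta\xi=\xi(\Delta z)$. If some labels differ, then $|\Delta z|\ge\tau$. In case (c) this is because the two points are not both central. If an entry of $\Delta\mathbf n_\beta$ is positive, then the same entry of $w(p^*_\beta)-w(q_\beta^*)$ is positive. Since $|\Delta y|\le\tau^3Y$, \eqref{centers} then gives
\[
\Delta\xi\ge-2D^2|\Delta z|/\Lambda_0-C\tau^3\ge-D^{-7}|\Delta z| .
\]
By symmetry,
\begin{equation}\label{sign}
\Delta a\cdot\Delta\xi<0\quad\Longrightarrow\quad|\Delta\xi|\le D^{-7}|\Delta z| .
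\end{equation}
We claim that
\begin{equation}\label{key}
I_n:=\nu_n|\Delta a|+(1-\nu_n)|\Delta\xi|\le3|\xi|_n|\Delta z_n|_n .
\end{equation}
This is clear if $\xi(\Delta z_n)=\nu_n\Delta a+(1-\nu_n)\Delta\xi$ has modulus at least $I_n/3$. Otherwise the two terms have opposite signs and $\nu_n|\Delta a|\le2|\Delta\xi|$. In all cases
\begin{equation}\label{drift}
|\Delta z_n-\Delta z|\le D^2\nu_n(|\Delta a|+|\Delta\xi|).
\end{equation}
So \eqref{sign} gives $I_n\le3D^{-7}|\Delta z|$ and $|\Delta z_n|\ge|\Delta z|/2$, which proves \eqref{key}.

For $n\ge1$, \eqref{schedule} and \eqref{key} give
\[
|\Delta k_n|_n=\omega_n|\Delta a-\Delta\xi|/|\xi|_n\le\delta I_n/|\xi|_n\le3\delta|\Delta z_n|_n .
\]
For $n=0$, note that $|\Delta a-\Delta\xi|\le2$, and that $\Delta a=0$ unless $|\Delta z|\ge\tau$. Thus $|\Delta k_0|\le2\tau^2|\Delta z|$. The right side of \eqref{drift} is at most $D^2I_n/\kappa_0\le3D^6|\Delta z_n|/\kappa_0$, which gives the lower bound in (1). The upper bound is \eqref{drift} with $\Delta a=0$.
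\end{proof}

\begin{prop}\label{prop-realize}
Suppose that $\Gamma\cap\Sigma_B$ is good for every floor. Then $\cH_\Gamma$ extends to a homeomorphism $H$ of $M$ such that $f\circ H$ is topologically conjugate to $f\circ h$, where $h$ is $C^0$-close to the identity and $h-\mathrm{id}$ is locally $C\delta$-Lipschitz.
\end{prop}

\begin{proof}
On a floor $B$ use the norm $\|(x,y,z)\|_n=|z|_n+K^{-N}(|x|+|y|)$. For all $p,q\in G$, with the true weights,
\[
|k_n(p)-k_n(q)|_n\le C\delta\|p_n-q_n\|_n .
\]
If $|\Delta x|_\infty>Y$ or $|\Delta y|>\tau^AY=K^{2N}$, this follows from $|k_n|_n\le\delta D$. Otherwise it follows from case (c) of Lemma \ref{lem-pair} and \eqref{freeze}.

Hence $p_n\mapsto k_n(p)$ is well defined, and it extends to a $C\delta$-Lipschitz map $\tilde k_n$ from the whole chart to $\mathbb R^c$, with $|\tilde k_n|_n\le D$. Put
\[
h_n=\mathrm{id}+b(N\chi_B-n)\,\tilde k_n .
\]
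By $(T_2)$, $h_n-\mathrm{id}$ is $C\delta$-Lipschitz for $\|\cdot\|_n$. So $h_n$ is a homeomorphism supported in $\Sigma_B$. Let $H=h_{N-1}\circ\dots\circ h_0$ on $\Sigma_B$, and $H=\mathrm{id}$ outside $\Sigma$. As in \eqref{stop}, at most one coefficient along a path is fractional, so $H=\cH_\Gamma$ on $\Gamma$.

Let $h=f^nh_nf^{-n}$ on $f^n(\Sigma_B)$ for $0\le n<N$, and $h=\mathrm{id}$ elsewhere. This is consistent by $(T_1)$. The length of $Df^nv$ is at least $\|v\|_n/C$, and it equals $|v|_n$ for center vectors. So $h$ has the required size. The conjugacy from $f\circ h$ to $f\circ H$ is $f^nh_{N-1}\cdots h_nf^{-n}$ on $f^n(\Sigma_B)$ for $1\le n<N$, and the identity elsewhere.
\end{proof}

\section{Trapping regions}\label{sec-proof}

We now prove Theorem \ref{main}, in five steps. The aim is a set $\Gamma$ that is mapped well inside itself by $f\circ\cH_\Gamma$ and is good on every floor.

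\step{Step 1. Orbits with jumps.}

A \emph{rough orbit} is a sequence $(q_n)$ in which $q_{n+1}$ is at distance less than $\varepsilon r$ from $f(q_n')$, where either $q_n'=q_n$, or $q_n,q'_n\in\cN(p)$ for some $p\in\Sigma$. Let $q=q_n$, or let $q$ be a point of $\Sigma$ with $q_n\in\cN(q)$. For $|m|\le2T_0$, the points $q_{n+m}$ and $f^m(q)$ differ by at most $K^{3T_0}Y$ in $(x,y)$ and $D^{3T_0/N}$ in $z$. By $(T_2)$,
\begin{equation}\label{shadow}
|\chi_B(q_{n+m})-\chi_B(f^mq)|<1/(100N)\qquad\text{for every floor }B .
\end{equation}

A \emph{complete rounding} of a point $p$ of a rounding floor is the point $p_N$ given by \eqref{round}, for any integer vectors $\mathbf n_\beta$ with $|\mathbf n_\beta-w(p)|_\infty\le1$. A rough orbit is \emph{admissible} if:
\begin{itemize}
\item $q_n'=q_n$ when $q_n\notin\Sigma$;
\item when $q_n\in\Sigma_B$, the point $q_n'$ lies in $\Sigma_B$ and differs from $q_n$ only in $z$, by at most $D^2$;
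\item when $B$ is a rounding floor and $\chi_B(q_n)\ge1$, the point $q_n'$ is a complete rounding of $q_n$.
\end{itemize}
Jumps given by any move $\cH_\Gamma$ satisfy these conditions. By $(T_1)$, for small $\varepsilon$ the visits of an admissible orbit to $\Sigma$ are at least $30N$ apart. Put
\begin{align*}
Z&=\{q\in W^a:\ |z|\le D^{-5},\ |y|\le D^{-5}Y,\ f^m(q)\notin\Sigma\text{ for }|m|\le T_0\},\\
\cR&=Z\cup W^e\cup\bigcup_{B\text{ squeezing}}\{\chi_B\ge3/2\}.
\end{align*}

\begin{lem}\label{lem-rough}
There is a constant $\ell\in\mathbb N$, independent of the exponents of $\gamma,\kappa_0,\kappa_1,\tau$, such that every rough orbit of length $\ell N$ meets $\cR$.
\end{lem}

\begin{proof}
Suppose that the orbit avoids $\cR$, and take $n$ at least $2T_0$ from both ends. By \eqref{shadow} and $(T_3)$, we have $q_n\in W^a$, $q_n'=q_n$, and $f^m(q_n)\notin\Sigma$ for $|m|\le T_0$. So the orbit follows the linear dynamics near an attracting orbit for $\ell N-4T_0$ steps, up to $o(1)$. For a large constant $\ell$, $(T_4)$, \eqref{strong} and Lemma \ref{lem-prep}(3) show that it enters $Z$, a contradiction.
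\end{proof}

\begin{lem}\label{lem-escape}
There is $n_1$, independent of $r$, such that no admissible orbit $q_{-n_1},\dots,q_0$ meets $W^e$ for the first time at $q_0$.
\end{lem}

\begin{proof}
Let $n_1=n_0+2T_0$, with $n_0$ large in terms of the size of $W^e$. For small $r$, such an orbit stays in $V$, near an escaping orbit. We have $q_{-n_0-T_0}\notin W$. By $(T_3)$ and \eqref{shadow}, the orbit undergoes a complete rounding on a first floor at some time $-n\le-n_0$.

Pull back from time $0$. The $x$-coordinate of $q'_{-n}$ has norm at most $1$. The class in $E^c/F$ of its $z$-coordinate, measured from the periodic point, has norm at most
\[
D^{1-n_0/(3N)}|z(q_0)|+\sum_{l\ge1}D^{1-10l}D^2+o(1)\le D^{-6}.
\]
So in the chart of the floor, $\xi_1(z(q'_{-n}))$ is within $D^{-4}$ of $1/(2\Theta)$. On the other hand $\psi_0(x)\ge1-C/Y$. So the same number is within $\kappa_0+C/Y$ of $\theta\cdot\mathbf n_0\in\mathbb Z/\Theta$, a contradiction.
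\end{proof}

Let $\cE\supset W^e$ be the set of initial points of admissible orbits of length at most $n_1$ that end in $W^e$. It shrinks to $P$ as $r\to0$. An admissible orbit that starts outside $\cE$ never enters $\cE$. Otherwise it could be continued to $W^e$, and its first entry there would contradict Lemma \ref{lem-escape}.

\step{Step 2. The invariant set.}

For a squeezing floor $B$, let $\Pi_B$ be the set of points with $\chi_B\ge1.1$ that end an admissible orbit of length $30cN$. By \eqref{shadow}, such an orbit undergoes a complete rounding on each rounding floor of the tower, and has no other jump. Put
\[
\cS=\Big(Z\cup\bigcup_{B\text{ squeezing}}\big(\Pi_B\cap\{\chi_B\ge3/2\}\big)\Big)\setminus\cE .
\]
This set is non-empty, by $(T_3)$ applied to a point far from $P$. Define $\Gamma^0=\varnothing$ and
\[
\Gamma^{t+1}=\cS\cup\big\{q:\ \operatorname{dist}\big(q,f(\cH_{\Gamma^t}(p))\big)<\varepsilon r\text{ for some }p\in\Gamma^t\big\}.
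\]
Each point of $\Gamma^t$ ends an admissible orbit that starts in $\cS$. Hence $\Gamma^t\cap\cE=\varnothing$. We also have
\begin{equation}\label{inPi}
\Gamma^t\cap\{\chi_B\ge1.1\}\subset\Pi_B\qquad\text{for each squeezing floor }B .
\end{equation}
Indeed, let the orbit start at $q\in\cS$ and have length $m$. If $m=0$ or $m\ge30cN$, the inclusion is clear. Otherwise $f^m(q)\in\Sigma_B$ by \eqref{shadow}. Then $q\notin Z$, and by $(T_1)$ the point $q$ lies in $\Sigma_{B'}$ for no squeezing floor $B'$. This contradicts $q\in\cS$.

It follows that $\Gamma^t\cap\cR=\cS$ for all $t\ge1$. Now let $q$ belong to the symmetric difference $\Gamma^{t+1}\triangle\Gamma^t$, with $t\ge1$. Then $q\notin\cR$. The move at $p\in\Sigma$ depends only on the part of the set in $\cN(p)$. So $q$ follows some point of $\Gamma^t\triangle\Gamma^{t-1}$ in a rough orbit. Repeating this, we contradict Lemma \ref{lem-rough} once $t>\ell N+1$.

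The sequence $\Gamma^t$ is therefore eventually equal to a set $\Gamma$. With $\cH=\cH_\Gamma$,
\begin{equation}\label{fixed}
\Gamma=\cS\cup\big\{q:\ \operatorname{dist}\big(q,f(\cH(\Gamma))\big)<\varepsilon r\big\}.
\end{equation}

\step{Step 3. Rounding creates clumps.}

Put $\gamma=D^{-30c-10}$. We take $\kappa_0\le D^{-\ell-10}$ small enough for the next lemma, and then
\[
\kappa_1=\kappa_0^{(6\ell+1)2^u},\qquad\tau=\kappa_1^{2\ell+3}.
\]

\begin{lem}\label{lem-plates}
Every $p\in\Pi_B$ lies in a $(\rho,\Lambda_0)$-clump of $\Pi_B\cap\{|x-x(p)|_\infty\le4Y\}$, for some power of two $\rho\in[\kappa_0,\gamma]$.
\end{lem}

\begin{proof}
Choose an admissible orbit for each point of $\Pi_B$, and let $\hat y$ be its $y$-coordinate on the first floor. Consider the points $q\in\Pi_B$ whose differences from $p$ satisfy
\[
|\Delta x|_\infty\le4Y,\quad|\Delta y|\le Y,\quad|\Delta z|\le2\gamma,\quad|\Delta\hat y|\le QY/10 .
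\]
On each rounding floor, their orbits differ from that of $p$ by at most $\tau^9Y$ in $x$ and $QY/10$ in $y$. Let $a_j$ be the value of $a$ on the $j$-th floor. By \eqref{triang}, later roundings do not change $\xi_j$. So on the last floor
\begin{equation}\label{heights}
\xi_j(\Delta z)=\Delta a_j+O(\kappa_0)\qquad(1\le j\le c).
\end{equation}
There $|\xi_j|\le D^{30c+2}$, and hence $|\Delta a_j|\le D^{-7}$.

Let $\mathbf n(q)$ be an integer vector nearest to $w$, at the point where the orbit of $q$ enters the $j$-th floor. Since $|a_j-\xi_j(z)|\le1$ at that point, $|\Delta w|_\infty\le3+Q/5$. So $|\mathbf n(q)-\mathbf n(p)|_\infty\le Q/4$. Freeze the weights at the orbit of $p$. Then
\begin{equation}\label{options}
a_j(q)=\theta\cdot\mathbf n(q)+\sigma(q)+O(\kappa_0),\qquad\sigma(q)=\sum_\beta\psi_\beta\,\theta\cdot(\mathbf n_\beta(q)-\mathbf n(q)).
\end{equation}
The entries of $\mathbf n_\beta-\mathbf n$ lie in $\{-1,0,1\}$, so $\sigma$ takes at most $J_0$ values. Up to $O(\kappa_0)$, each $a_j$ thus takes at most $J_0Q^{s+1}$ values.

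The matrix $(\xi_j(e_l))$ is triangular with unit diagonal, so $|z|\le D^C\max_j|\xi_j(z)|$. By \eqref{heights}, the points $z(q)$ lie in $J=(J_0Q^{s+1})^c$ sets of diameter at most $D^C\kappa_0$. Choose $\kappa_0$ so that
\[
D^C\kappa_0\le\kappa_0^{1/2},\qquad \kappa_0^{1/2}(8\Lambda_0)^{2J+3}\le\gamma .
\]
There are then $2J+1$ disjoint intervals $(\rho/(2\Lambda_0),2\rho]$, each longer than $\kappa_0^{1/2}$, with $\rho\le\gamma$ a power of two. One of them contains none of the distances $|\Delta z|$. Fix this $\rho$.

It remains to confine chains in the $y$-direction. Use \eqref{options} on the first floor. If $\sigma(q)=\sigma(q')$, then $\mathbf m=\mathbf n(q)-\mathbf n(q')$ satisfies $|\theta\cdot\mathbf m|<1/\Theta$. So $\sum Q^i\mathbf m_i=0$, and $|\mathbf m|_\infty\le Q/2$ forces $\mathbf m=0$. Since $w_i-w_0=\hat y_i/Y$, the values $\hat y(q)$ lie in at most $J_0$ sets of diameter $2\sqrt s\,Y$.

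A $\rho$-link changes $\hat y$ by at most $K^{30cN}\gamma^AY+o(1)\le Y$. By induction on its length, a chain of $\rho$-links from $p$ therefore stays among the points considered, and satisfies
\[
|\Delta z|\le\rho/(2\Lambda_0),\qquad|\Delta\hat y|\le J_0(2\sqrt s+1)Y\le QY/20 .
\]
By \eqref{strong} and \eqref{eta}, it also satisfies $|\Delta y|\le\tau^3Y/2$. So the $\rho$-component of $p$ is the required clump.
\end{proof}

By \eqref{inPi}, we conclude that on a squeezing floor
\begin{equation}\label{renew}
\rho_\beta(p)\ge\kappa_0\qquad\text{whenever }p\in G_\beta\text{ and }\chi_B(p)\ge1.2 .
\end{equation}

\step{Step 4. Clumps survive until they are created again.}

We show that $\Gamma\cap\Sigma_B$ is good for every floor. Fix $p\in\Gamma\cap\Sigma$. By \eqref{fixed}, we can trace $p$ backwards in $\Gamma$, stopping if we reach $\cS$. This gives an admissible orbit $(p^i)_{i\le0}$ with $p^0=p$, whose jumps are given by $\cH$. We call a time $i$
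\begin{itemize}
\item a \emph{visit} if $p^i\in\Sigma$;
\item a \emph{renewal} if $\chi_B(p^i)\ge1.2$ for a squeezing floor $B$;
\item \emph{deep} if $p^i$ differs from a point of $Z$ by at most $DY$ in $x$, $D^{-5}Y$ in $y$ and $D^{-5}$ in $z$.
\end{itemize}
Points of $\cS=\Gamma\cap\cR$ give renewals or deep times. By Lemma \ref{lem-rough}, the last such time $i_0$ satisfies $i_0\ge-\ell N$.

Suppose that $i_0$ is deep. From then on the orbit stays in $V$ near an attracting orbit, and the floors that it visits have the linear charts centered on that orbit. We have $|y|\le Y/D$ throughout, and $|z|\le D^{-3}$ at the first visit. The move sends a central point to a point with $|z|\le2D$. Before the next visit, $z$ is contracted by a factor $D^{-9}$, up to $o(1)$. By induction, $p$ is central.

Now suppose that $i_0$ is a renewal. If $i_0=0$, we use \eqref{renew}. Otherwise we consider two statements about a visit $i$, in the chart of the floor visited:
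\begin{itemize}
\item $\mathrm{In}_i(\rho,\Lambda)$: the point $p^i$ lies in a $(\rho,\Lambda)$-clump of $\Gamma\cap\{|x-x(p^i)|_\infty\le4Y\}$;
\item $\mathrm{Out}_i(\rho,\Lambda)$: the point $\cH(p^i)$ lies in a $(\rho,\Lambda)$-clump of $\cH(\Gamma)\cap\{|x-x(p^i)|_\infty\le\tau^9Y\}$.
\end{itemize}
Our parameters will satisfy
\begin{equation}\label{range}
\tau/\kappa_1\le\rho\le\gamma,\qquad1/\kappa_0\le\Lambda\le1/\kappa_1 .
\end{equation}
In this range, $\mathrm{In}_i(\rho,\Lambda)$ implies that $\rho_\beta(p^i)\ge\rho/2$ whenever $p^i\in G_\beta$.

\begin{lem}\label{lem-track}
The following hold, where \eqref{range} is assumed in (2) and (3).
\begin{enumerate}
\item $\mathrm{Out}_{i_0}(\rho,\kappa_1^{-1/2^u})$ holds for some $\rho\in[\kappa_0\kappa_1,\gamma]$.
\item If $i_0\le i<i'\le0$ are consecutive visits, then $\mathrm{Out}_i(\rho,\Lambda)$ implies $\mathrm{In}_{i'}(\kappa_0\rho,\kappa_0^2\Lambda)$.
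\item $\mathrm{In}_i(\rho,\Lambda)$ implies $\mathrm{Out}_i(\kappa_0^3\mu\rho,\kappa_0^4\Lambda)$ for some $\mu\in[\kappa_1,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) and (3), put $G'=\Gamma\cap\cN(p^i)\cap\{|x-x(p^i)|_\infty\le\tau^9Y\}$. Moves preserve $x$ and $y$, and change $z$ by at most $D^2$. So only points of $G'$ matter. We freeze the weights at $x(p^i)$. By \eqref{freeze}, this costs less than $\tau^8$.

(1) All points of $G'$ run their whole path. Order the active indices $\beta_1,\dots,\beta_m$, where $m\le2^u$, so that the scales $\rho_j=\rho_{\beta_j}(p^{i_0})\ge\kappa_0$ are non-decreasing. Put
\[
\sigma_j=\kappa_1+\psi_{\beta_1}+\dots+\psi_{\beta_j}\qquad(0\le j\le m).
\]
Since $\sigma_m/\sigma_0\ge1/\kappa_1$, some $l$ satisfies $\sigma_l\ge\kappa_1^{-1/2^u}\sigma_{l-1}$. Then $\psi_{\beta_l}\ge\sigma_l/2$.

Let $\Omega$ be the $\rho_l$-component of $p^{i_0}$ in $G'$. It lies in $\Omega_{\beta_j}(p^{i_0})$ for $j\ge l$. For $j<l$ and $q\in\Omega$ we have $\rho_{\beta_j}(q)\le\rho_l$. Otherwise $\Omega_{\beta_j}(q)$ would contain $p^{i_0}$, and $\rho_j$ would exceed $\rho_l$. So for $j<l$ the points $z(q^*_{\beta_j})$, $q\in\Omega$, lie within $3\rho_l/\Lambda_0$ of one another. Hence $\cH(\Omega)$ has $z$-diameter at most $4\sigma_{l-1}\rho_l/\Lambda_0$.

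Let $q\in\Omega$ and $q'\in G'\setminus\Omega$ satisfy $|\Delta y|\le\rho_l^AY$. Then $|\Delta z|>\rho_l$. So the pair is regular of type (b), and $q'\notin\Omega_{\beta_l}(q)$. Lemma \ref{lem-pair}(2) gives $|\Delta z_N|\ge\sigma_l\rho_l/4$. Thus $\cH(\Omega)$ is the required clump, with $\rho=\sigma_l\rho_l/5$.

(2) Put $n=i'-i$, so that $30N\le n\le\ell N$, and let $\Omega$ be the given clump. Let $\Omega'$ be the set of points of $\Gamma\cap\{|x-x(p^{i'})|_\infty\le4Y\}$ that end an $\varepsilon r$-pseudo-orbit of $f$ of length $n$ starting in $\Omega$. It contains $p^{i'}$. By the linear approximation, its $y$-diameter is at most $\tau^3Y$, and its $z$-diameter is at most $D^\ell\rho/\Lambda+o(1)\le\rho/(\kappa_0\Lambda)$.

Let $q'\in\Gamma$ lie in the same $x$-range and be $\kappa_0\rho$-linked to $q\in\Omega'$. Trace $q'$ backwards in $\Gamma$. As long as no jump occurs, its orbit differs from the pseudo-orbit of $q$ by at most $D^\ell\kappa_0\rho+o(1)\le\rho$ in $z$, and by at most $K^{\ell N}(\kappa_0\rho)^AY+o(1)\le\rho^AY$ in $y$. So at time $j$ it differs from $p^j$ by at most $CY$ in $x$, $C\tau^3Y$ in $y$ and $2\gamma$ in $z$.

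For $i<j\le i'$, no point of $\cS$ is this close to $p^j$, because $j$ is neither a renewal nor deep. For $i<j<i'$, no jump can end this close to $p^j$, because all $\chi_B(p^j)$ vanish. So the orbit of $q'$ goes back, without jumps, to a point of $\cH(\Gamma)$ at time $i$. This point is $\rho$-linked to $\Omega$. By \eqref{strong} and \eqref{eta}, it satisfies $|x-x(p^i)|_\infty\le\tau^9Y$. Hence it lies in $\Omega$, and $q'\in\Omega'$. So $\Omega'$ is a clump.

(3) If $\chi_B(p^i)\le1/(10N)$, no point of $\cN(p^i)$ is moved, and we take $\mu=1$. Otherwise $G'\subset\Sigma_B$, and \eqref{stop} holds on $G'$ with a single index $n$. Put $\mu=1$ on a rounding floor and $\mu=1-\nu_n$ on a squeezing floor. For a regular pair in $G'$, write $\Delta z'$ for the $z$-difference of the images under $\cH$. By \eqref{stop}, Lemma \ref{lem-pair} and $(T_2)$,
\[
|\Delta z'-\Delta z_n|_n\le\tfrac12|\Delta z_n|_n+\tau^7 .
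\]

Let $\Omega$ be the $(\rho/2)$-component of $p^i$ in $G'$. It lies in the given clump, and in $\Omega_\beta(p^i)$ for all active $\beta$. Pairs in $\Omega$ are regular of type (a). Since $\mu\rho/\Lambda\ge\tau^2$, Lemma \ref{lem-pair} gives
\[
|\Delta z'|\le D^7\mu\rho/\Lambda\le\mu\rho/(\kappa_0\Lambda).
\]
A pair $q\in\Omega$, $q'\in G'\setminus\Omega$ with $|\Delta y|\le(\rho/2)^AY$ has $|\Delta z|>\rho/2$. It is regular of type (b), so
\[
|\Delta z'|\ge D^{-3}\kappa_0^2\mu\rho>\kappa_0^3\mu\rho .
\]
Thus $\cH(\Omega)$ is the required clump.
\end{proof}

Start from (1), and apply (2) and (3) alternately, each at most $\ell$ times. Throughout,
\[
\Lambda\ge\kappa_0^{6\ell}\kappa_1^{-1/2^u}=1/\kappa_0,\qquad\rho\ge\kappa_0\kappa_1(\kappa_0^4\kappa_1)^\ell\ge\tau/\kappa_1 .
\]
So \eqref{range} remains valid, and we reach $\mathrm{In}_0(\rho,\Lambda)$. Hence $\rho_\beta(p)>0$ whenever $p\in G_\beta$. This proves that $\Gamma$ is good on every floor.

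\step{Step 5. Conclusion.}

Let $H$ and $h$ be given by Proposition \ref{prop-realize}, and let $U$ be the interior of $\Gamma$. By \eqref{fixed}, $\Gamma$ contains the $\varepsilon r$-neighborhood of the non-empty set $f(H(\Gamma))$. So $U\ne\varnothing$ and $f(H(\overline U))\subset U$.

Take $p\in\cS\cap\Pi_B$, and $\rho$ as in Lemma \ref{lem-plates}. A point with the same $x$ and $y$ as $p$, at $z$-distance $\rho$ from $p$, is not in $\Pi_B$. By \eqref{inPi} it is not in $\Gamma$. Hence $U\ne M$.

So $f\circ H$ has a trapping region, and so does the conjugate map $f\circ h$. Smoothing $h$ gives a $C^\infty$ diffeomorphism $\tilde h$, arbitrarily $C^0$-close to $h$ and at $C^1$-distance at most $C\delta$ from the identity. Then $f\circ\tilde h$ has a trapping region, and its $C^1$-distance from $f_0$ is at most $C\delta$. Since $\delta$ was arbitrarily small, Theorem \ref{main} follows. \qed

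\begin{thebibliography}{99}

\bibitem{AU26} F. Argentieri and A. Ulliana, \emph{Advances on stable ergodicity of toral automorphisms}, arXiv:2603.23778.

\bibitem{AB06} A. Avila and J. Bochi, \emph{A generic $C^1$ map has no absolutely continuous invariant probability measure}, Nonlinearity, \textbf{19} (2006), 2717--2725.

\bibitem{BC04} Ch. Bonatti and S. Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math., \textbf{158} (2004), 33--104.

\bibitem{BD96} Ch. Bonatti and L. J. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math., \textbf{143} (1996), 357--396.

\bibitem{BDP03} Ch. Bonatti, L. J. D\'iaz and E. R. Pujals, \emph{A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources}, Ann. of Math., \textbf{158} (2003), 355--418.

\bibitem{BG10} Ch. Bonatti and N. Guelman, \emph{Axiom A diffeomorphisms derived from Anosov flows}, J. Mod. Dyn., \textbf{4} (2010), 1--63.

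\bibitem{Cr11} S. Crovisier, \emph{Partial hyperbolicity far from homoclinic bifurcations}, Adv. Math., \textbf{226} (2011), 673--726.

\bibitem{CP26} S. Crovisier and R. Potrie, \emph{Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms}, arXiv:2607.04496.

\bibitem{GPS94} M. Grayson, C. Pugh and M. Shub, \emph{Stably ergodic diffeomorphisms}, Ann. of Math., \textbf{140} (1994), 295--329.

\bibitem{HPS77} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{HW17} I. Hirshberg and J. Wu, \emph{The nuclear dimension of $C^*$-algebras associated to homeomorphisms}, with an appendix by G. Szab\'o, Adv. Math., \textbf{304} (2017), 56--89; arXiv:1509.01508.

\bibitem{Kan94} I. Kan, \emph{Open sets of diffeomorphisms having two attractors, each with an everywhere dense basin}, Bull. Amer. Math. Soc., \textbf{31} (1994), 68--74.

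\bibitem{LSX25} W. Li, Y. Shi and M. Xia, \emph{Robust transitivity of partially hyperbolic diffeomorphisms with interval central leaves}, arXiv:2509.21954.

\bibitem{Ma78} R. Ma\~n\'e, \emph{Contributions to the stability conjecture}, Topology, \textbf{17} (1978), 383--396.

\bibitem{Pu67} C. Pugh, \emph{The closing lemma}, Amer. J. Math., \textbf{89} (1967), 956--1009.

\bibitem{RH05} F. Rodriguez Hertz, \emph{Stable ergodicity of certain linear automorphisms of the torus}, Ann. of Math., \textbf{162} (2005), 65--107.

\bibitem{RRU07} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \emph{A survey on partially hyperbolic dynamics}, arXiv:math/0609362.

\bibitem{Sc98} S. J. Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations, \textbf{148} (1998), 334--350.

\bibitem{Shi14} Y. Shi, \emph{Partially hyperbolic diffeomorphisms on Heisenberg nilmanifolds and holonomy maps}, C. R. Math. Acad. Sci. Paris, \textbf{352} (2014), 743--747.

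\bibitem{TZ26} M. Tsujii and Z. Zhang, \emph{Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow}, arXiv:2604.18891.

\bibitem{Xia23} M. Xia, \emph{Topological transitivity of Kan-type partially hyperbolic diffeomorphisms}, arXiv:2303.08539.

\end{thebibliography}

\end{document}
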